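\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\Aff}{\operatorname{Aff}_+(\R)}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\wh}{\widehat}
\newcommand{\SLt}{\widetilde{SL}_2(\R)}

\begin{document}

\begin{abstract}
We show that the affine group of the line acts smoothly and locally freely on the sphere $S^n$ exactly when $n=7,11,15,\ldots$. This settles the non-abelian case of Milnor's rank problem for two-dimensional Lie groups. The actions are assembled from the geodesic and horocycle flows of a Brieskorn homology sphere. We also prove that, after multiplication by a large sphere, the Euler characteristic is the only obstruction to a locally free action of any simply connected solvable Lie group.
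\end{abstract}

\title{Locally free actions of the affine group on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

This note determines which spheres carry two everywhere independent smooth vector fields $X,Y$ with $[X,Y]=Y$. Such a pair generates a locally free action of the group $\Aff$ of maps $x\mapsto ax+b$ with $a>0$.

\begin{thm}\label{thm:main}
The standard sphere $S^n$ admits a smooth locally free action of $\Aff$ if and only if
\[
n\equiv 3 \pmod 4\qquad\text{and}\qquad n\geq 7.
\]
In these dimensions the action can be chosen to preserve a smooth volume form.
\end{thm}

Milnor's rank problem asks how many independent vector fields on a sphere can be made to commute, and Lima \cite{Lima} showed that for $S^3$ the answer is one. There are two Lie algebras of dimension two, and Theorem \ref{thm:main} answers the same question for the non-abelian one. Locally free actions of $\Aff$ on closed $3$--manifolds are very constrained: Ghys \cite{Ghys} proved that the volume preserving ones are homogeneous, and Asaoka \cite{Asaoka} completed the classification. In higher dimensions, the closest result we know of is the construction by Gogolev, Ontaneda and Rodriguez Hertz \cite{GOH} of uniformly expanded foliations on certain simply connected torus bundles. To our knowledge no locally free action of $\Aff$ on a sphere has appeared before.

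We do not know whether every simply connected solvable Lie group acts locally freely on some sphere. Our method does show that one additional factor is enough.

\begin{thm}\label{thm:second}
Let $G$ be a simply connected solvable Lie group and let $M$ be a closed connected manifold with $\chi(M)=0$. Then $G$ acts smoothly and locally freely on $M\times S^m$ for all sufficiently large $m$.
\end{thm}

For instance, $G$ acts locally freely on $S^1\times S^m$ and on $S^3\times S^m$. If $G$ is non-trivial, the hypothesis $\chi(M)=0$ is necessary, as one sees by taking $m$ even. Corollary \ref{cor:semisimple} gives a consequence for semisimple groups.

Both theorems rest on the fact that an action of a triangular Lie algebra can be deformed to the trivial action. This device has been used by Plante \cite{Plante} and Hirsch \cite{Hirsch} to construct actions with singular orbits. We keep all orbits non-singular by turning an action off only where a second, commuting action is already running. The same pattern occurs for circle actions in the $T$--structures of Cheeger and Gromov \cite{CG}.

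Section \ref{sec:contract} sets up these deformations and the homogeneous actions to which we apply them. In Section \ref{sec:handles} we extend free actions over a class of generalized handles; this is needed only for Theorem \ref{thm:second}. The two theorems are proved in Section \ref{sec:proof}, and Section \ref{sec:remarks} records some consequences and the limits of the method.

\section{Contractions of Lie algebras}\label{sec:contract}

An \emph{action} of a real Lie algebra $\g$ on a manifold $N$ is a homomorphism $\rho$ from $\g$ to the Lie algebra of smooth vector fields on $N$. It is \emph{free} at $x\in N$ if the map $\xi\mapsto\rho(\xi)_x$ is injective, and \emph{free} if this holds at every point. When $N$ is closed, the Lie--Palais theorem identifies free actions of $\g$ with smooth locally free actions of the corresponding simply connected group. We write $\aff$ for the Lie algebra of $\Aff$.

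\subsection{Turning an action off}

The following notion is Hirsch's algebraic contractibility \cite{Hirsch}.

\begin{definition}
A \emph{contraction} of $\g$ is a smooth family $\{\delta_t\}_{t\in\R}$ of Lie algebra endomorphisms of $\g$ such that $\delta_t=0$ for $t\leq0$ and $\delta_t=\id$ for $t\geq1$.\hfill$\Box$
\end{definition}

For $r\geq2$, let $\bb_r\subset\mathfrak{sl}_r(\C)$ be the algebra of upper triangular matrices, regarded as a real Lie algebra.

\begin{lemma}\label{lem:contraction}
The Lie algebras $\aff$ and $\bb_r$ admit contractions. Every solvable real Lie algebra embeds in some $\bb_r$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$ let $\sigma_s:\bb_r\to\bb_r$ fix the diagonal entries and multiply the $(i,j)$ entry by $s^{j-i}$ for $i<j$. For $s>0$ this is conjugation by a diagonal matrix, so by continuity every $\sigma_s$ is an endomorphism. The image of $\sigma_0$ is abelian, so every multiple $s\sigma_0$ is an endomorphism too. We obtain a contraction by following the path $s\sigma_0$ and then the path $\sigma_s$, each reparametrized to be constant near its ends. It preserves the subalgebra of real matrices, which for $r=2$ is $\aff$.

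By the theorems of Ado and Lie, a solvable real Lie algebra has a faithful complex representation by upper triangular matrices. Adding a one-dimensional summand makes this representation traceless.
\end{proof}

Let $\{\delta_t\}$ be a contraction of $\g$ and let $\rho$ be an action of $\g$ on $N$. The formula
\begin{equation}\label{eq:off}
\wh\rho(\xi)_{(x,t)}=\big(\rho(\delta_t\xi)_x,\,0\big)
\end{equation}
defines an action on $N\times\R$, because brackets of vector fields tangent to the levels of $t$ are computed level by level. It is trivial for $t\leq0$ and equals $\rho$ for $t\geq1$. Using this twice, we can pass from one free action to another.

\begin{lemma}\label{lem:switch}
Suppose that $\g$ admits a contraction, and let $\rho$, $\rho'$ be free actions of $\g$ on $N$, $N'$. Then $N\times N'\times[0,1]$ carries a free action which preserves the last coordinate $t$, is given by $\rho$ alone for $t\leq\frac14$, and is given by $\rho'$ alone for $t\geq\frac34$.
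\end{lemma}

\begin{proof}
On the level $t$, let $\xi$ act by the vector field $\big(\rho(\delta_{3-4t}\xi),\rho'(\delta_{4t-1}\xi)\big)$. Its first component is $\rho(\xi)$ for $t\leq\frac12$, and its second is $\rho'(\xi)$ for $t\geq\frac12$. Hence the action is free on every level.
\end{proof}

\subsection{Homogeneous models}

Let $\Gamma$ be a discrete subgroup of a Lie group $H$. Left-invariant vector fields descend to $\Gamma\backslash H$ and give a free action of the Lie algebra of $H$, and hence of each of its subalgebras. If $H$ is unimodular, this action preserves the Haar volume.

\begin{lemma}\label{lem:brieskorn}
There is a compact contractible smooth $4$--manifold $W$ whose boundary is connected and carries a free, volume preserving action of $\aff$.
\end{lemma}

\begin{proof}
Consider the Brieskorn homology sphere
\[
\Sigma(2,5,7)=\{z_1^2+z_2^5+z_3^7=0\}\cap S^5\subset\C^3 .
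\]
Akbulut and Kirby \cite{AK} proved that it bounds a compact contractible smooth $4$--manifold. Milnor \cite{Milnor} proved that $\Sigma(p,q,r)$ is diffeomorphic to $\Gamma\backslash\SLt$, for a discrete subgroup $\Gamma$, whenever $\frac1p+\frac1q+\frac1r<1$. This applies since $\frac12+\frac15+\frac17=\frac{59}{70}$. Finally, $\SLt$ is unimodular and $\aff\subset\mathfrak{sl}_2(\R)$.
\end{proof}

\begin{lemma}\label{lem:Q}
For each $r\geq2$ there is a closed connected parallelizable manifold $Q$, of dimension $q\geq6$, with a free action of $\bb_r$. For $e\geq q+1$, the product $Q\times D^e$ embeds in $\R^{q+e}$.
\end{lemma}

\begin{proof}
Every connected semisimple Lie group has a cocompact lattice \cite{Borel}, so we may take $Q=\Gamma\backslash SL_r(\C)$. This manifold embeds in $\R^{q+e}$. Its normal bundle is stably trivial and has rank $e>q$, so it is trivial.
\end{proof}

\section{Handles with a free action}\label{sec:handles}

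Throughout this section we fix $\g=\bb_r$, a manifold $Q$ as in Lemma \ref{lem:Q}, and $e=q+1$.

\begin{definition}
A compact manifold $A$ is \emph{admissible} if it carries a free action of $\g$ which is tangent to $\partial A$ and commutes with an inward pointing vector field defined near $\partial A$. It is \emph{stably admissible} if $A\times D^c$ is admissible for some $c\geq0$.\hfill$\Box$
\end{definition}

The flow of the inward vector field gives a collar on which the action is independent of the collar coordinate. If $A$ is admissible then so is $A\times D^c$: we act on the first factor and round the corner using the two collar coordinates, which are invariant. Hence, if $A$ is stably admissible, $A\times D^c$ is admissible for all large $c$.

\subsection{Attaching a $Q$--handle}

A \emph{$Q$--handle of index $k$} is a copy of $Q\times D^k\times D^l$, attached to a manifold $A$ along an embedding
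\[
\phi:Q\times S^{k-1}\times D^l\longrightarrow\partial A .
\]
The handle has a free action, through the factor $Q$. In the next statement $\phi$ need not be equivariant in any sense. The proof uses an auxiliary copy of $Q$, placed in the stabilizing disc, to carry the action from $A$ to the handle.

\begin{prop}\label{prop:handle}
Let $A'$ be obtained from a stably admissible manifold $A$ by attaching a $Q$--handle. Then $A'$ is stably admissible.
\end{prop}

\begin{proof}
Multiplying by a disc turns a $Q$--handle into a $Q$--handle, so we may assume that $A$ is admissible. If $k=0$, then $A'$ is the disjoint union of $A$ and $Q\times D^l$ and is admissible. Suppose that $k\geq1$, and let $N=\partial A$, a closed manifold with a free action. Put $c=q+e$ and fix an embedding $Q\times D^e\subset\Int D^c$. The boundary of $A\times D^c$ contains $N\times D^c$, and we attach three pieces there.

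\smallskip
\emph{Step 1.} Attach
\[
E_1=N\times Q\times D^e\times[0,1]
\]
along its bottom face $N\times Q\times D^e\subset N\times D^c$. Apply Lemma \ref{lem:switch} to $N$ and $Q$, and act trivially on $D^e$. This gives a free action on $E_1$ which agrees with the action on $A\times D^c$ near the level $t=0$, and involves only the factor $Q$ near $t=1$.

\smallskip
\emph{Step 2.} Let $\Delta\subset D^l\times D^e$ be the round ball of radius $\frac12$ about the origin. Attach
\[
E_2=Q\times Q\times S^{k-1}\times\Delta\times[1,2]
\]
to the top face of $E_1$ by the embedding
\[
(x,y,u,(v,w),1)\longmapsto(\phi(x,u,v),y,w,1).
\]
This embedding is equivariant for the action on the variable $y$. By Lemma \ref{lem:switch}, the action extends to a free action on $E_2$ which involves only the variable $x$ near $t=2$.

\smallskip
\emph{Step 3.} The variables $(y,v,w)$ identify $Q\times\Delta$ with a codimension zero submanifold of $D^l\times D^c$. Choose a small round ball $\Delta'\subset D^l\times D^c$ in its interior, and attach
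\[
E_3=Q\times D^k\times\Delta'
\]
to the top face of $E_2$ along $Q\times S^{k-1}\times\Delta'$, with $x$ as the variable in $Q$. The action on $x$ extends freely over $E_3$.

\smallskip
Let $A''$ be the union of $A\times D^c$, $E_1$, $E_2$ and $E_3$. New corners occur only at the levels $t=0,1,2$. Near each of these levels, and on $E_3$, the manifold $A''$ is the product of a closed manifold with a free action and a manifold with corners on which the action is trivial. We round the corners in this second factor, and choose an inward vector field tangent to it. On the remaining parts of $E_1$ and $E_2$ we use the inward radial fields of $D^e$ and $\Delta$. All these fields commute with the action. They can be patched with each other and with the field on $A\times D^c$ by invariant cut-off functions, namely functions of $t$, of the collar coordinate of $A$, and, on $A\times D^c$ and near $t=0$, of the point of $D^c$. Thus $A''$ is admissible.

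It remains to identify $A''$. Each of $E_1$ and $E_2$ is an external collar on a compact codimension zero submanifold of the boundary, so attaching it does not change the diffeomorphism type. After these collars are absorbed, $E_3$ is attached to $A\times D^c$ by the restriction of $\phi\times\id_{D^c}$ to $Q\times S^{k-1}\times\Delta'$. This is the handle of $A'\times D^c$ with its cocore $D^l\times D^c$ shrunk to $\Delta'$. Hence $A''\cong A'\times D^c$.
\end{proof}

\subsection{Round handles}

Two $Q$--handles can be attached so that the topology of $Q$ cancels out.

\begin{lemma}\label{lem:circle}
Let $d=q+e$. Then $S^1\times D^d$ is the union of a $Q$--handle of index $0$ and a $Q$--handle of index $1$.
\end{lemma}

\begin{proof}
Attach $Q\times D^1\times D^e$ to $Q\times D^{e+1}$ as follows. One foot goes to $Q\times D^e_+\subset Q\times S^e$ by the identity, where $D^e_+$ is a hemisphere. The other foot goes into a ball in the complement of $Q\times D^e_+$, by the embedding of Lemma \ref{lem:Q}. After composing with a reflection of that ball if necessary, the resulting $(d+1)$--manifold $R$ is orientable.

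Projected to $Q$, the first attaching map is the identity and the second is null-homotopic. So $R$ is homotopy equivalent to the mapping torus of a constant map $Q\to Q$. This space is the cone on $Q$ with its apex identified to a point of its base, and it is homotopy equivalent to $S^1$.

The manifold $R$ has an ordinary handle decomposition with indices at most $q+1$. Dually, it is obtained from $\partial R$ by attaching handles of index at least $e\geq3$. Hence $\partial R$ is connected and $\pi_1(\partial R)\to\pi_1(R)$ is an isomorphism.

Choose an embedded circle in $\Int R$ generating $\pi_1(R)$. As $R$ is orientable, its tubular neighbourhood is $S^1\times D^d$. Let $Z$ be the closure of the complement. Both boundary components of $Z$ include by isomorphisms on $\pi_1$. Excision in the universal cover shows that $S^1\times S^{d-1}\to Z$ is a homotopy equivalence, and duality gives the same for $\partial R\to Z$. So $Z$ is an $h$--cobordism of dimension at least six with fundamental group $\Z$. Since $\operatorname{Wh}(\Z)=0$, the $s$--cobordism theorem \cite{Kervaire} shows that $Z$ is a product. Therefore $R\cong S^1\times D^d$.
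\end{proof}

A \emph{round handle of index $k$} is a copy of $S^1\times D^k\times D^l$ attached along $S^1\times S^{k-1}\times D^l$.

\begin{cor}\label{cor:round}
A compact manifold built from the empty set by attaching round handles is stably admissible.
\end{cor}

\begin{proof}
Multiply the manifold by $D^d$. A round handle of index $k$ becomes $R\times D^k\times D^l$, attached along $R\times S^{k-1}\times D^l$, where $R=S^1\times D^d$. By Lemma \ref{lem:circle}, this amounts to attaching a $Q$--handle of index $k$ and then one of index $k+1$. Now apply Proposition \ref{prop:handle} to each $Q$--handle in turn.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:second}}\label{sec:proof}

The construction for Theorem \ref{thm:main} is easiest to see in dimension seven. If $W$ is the manifold of Lemma \ref{lem:brieskorn}, then $W\times W$ is a ball, and so
\[
S^7=(\partial W\times W)\cup(W\times\partial W).
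\]
Each half carries a free action through its factor $\partial W$. Lemma \ref{lem:switch} joins the two actions across a collar of $\partial W\times\partial W$. We now carry this out for any number of factors.

\subsection{Products of contractible manifolds}

It is classical that products of compact contractible manifolds are balls in high dimensions. The short argument is included in the next proof.

\begin{prop}\label{prop:join}
Suppose that $\g$ admits a contraction. Let $W$ be a compact contractible $p$--manifold whose boundary is connected and carries a free action of $\g$. If $k\geq2$ and $kp\geq6$, then $\g$ acts freely on $S^{kp-1}$. If the action on $\partial W$ preserves a volume form, then so does the action on the sphere.
\end{prop}

\begin{proof}
Let $\wh W=W\cup(\partial W\times[0,\infty))$. Let $\g$ act trivially on $W$ and by the formula \eqref{eq:off} on the cylindrical end. This is a smooth action, and it is free where $t\geq1$.

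Choose a smooth unbounded function $\psi:\R\to[0,\infty)$ with $\psi(t)=0$ for $t\leq0$, with $\psi'(t)>0$ for $t>0$, and with $\psi(1)=1/k$. Define $f:\wh W\to[0,\infty)$ to be $0$ on $W$ and $\psi(t)$ on the end. Then $f$ is smooth, proper and invariant, and it has no critical points in $\{f>0\}$. The action is free on $\{f\geq1/k\}$.

Let $\g$ act diagonally on $\wh W^k$, and consider the invariant function
\[
F(w_1,\ldots,w_k)=f(w_1)+\cdots+f(w_k).
\]
It is proper and has no critical points in $\{F>0\}$. So $S=F^{-1}(1)$ is a closed invariant hypersurface. At each point of $S$ we have $f(w_i)\geq1/k$ for some $i$. The $i$th component of the action is free there, and therefore the action on $S$ is free.

Next we show that $S$ is the standard sphere. By Ehresmann's theorem, $F$ identifies $\{F>0\}$ with $S\times(0,\infty)$. Hence the compact manifold $B=\{F\leq1\}$ is a deformation retract of $\wh W^k$, and is contractible. For the same reason, $S=\partial B$ is homotopy equivalent to
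\[
\{F>0\}=U_1\cup\cdots\cup U_k,\qquad U_i=\{w_i\notin W\}.
\]
Every intersection of the open sets $U_i$ is non-empty and connected, because $\partial W$ is connected. Fix a base point $w^0$ lying in all of them. By van Kampen's theorem, the groups $\pi_1(U_i,w^0)$ generate the fundamental group of the union.

Since $\wh W$ is contractible, each loop in $U_i$ is homotopic in $U_i$ to a loop along which only the $i$th coordinate varies. Such a loop lies in the slice
\[
\{w:\ w_j=w^0_j\text{ for all }j\neq i\}\cong\wh W .
\]
This slice is contractible, and it is contained in $U_j$ for any $j\neq i$. As $k\geq2$, it follows that $S$ is simply connected. By Smale's theorem \cite{Smale}, a compact contractible manifold of dimension at least six with simply connected boundary is diffeomorphic to a disc. Thus $B\cong D^{kp}$ and $S\cong S^{kp-1}$.

Finally, suppose that the action on $\partial W$ preserves a volume form $\mu$. Extend $dt\wedge\mu$ from the end to a volume form on $\wh W$. This form is invariant, and so is the product volume form $\Omega$ on $\wh W^k$. The volume form $\nu$ on $S$ determined by $dF\wedge\nu=\Omega$ is then invariant as well.
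\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:contraction} and \ref{lem:brieskorn}, Proposition \ref{prop:join} applies with $\g=\aff$ and $p=4$. It gives a free, volume preserving action on $S^{4k-1}$ for every $k\geq2$.

Conversely, let $X,Y$ be everywhere independent vector fields on $S^n$ with $[X,Y]=Y$. A sphere has two independent vector fields only if $n\equiv3\pmod4$; see \cite{Adams}. It remains to exclude $n=3$, for which the argument is well known. Choose a $1$--form $\theta$ with $\theta(X)=0$ and $\theta(Y)=-1$. Then
\begin{equation}\label{eq:exact}
d\theta(X,Y)=-\theta([X,Y])=1 .
\end{equation}
By Stokes' theorem, the foliation spanned by $X$ and $Y$ has no compact leaf. But every smooth codimension one foliation of $S^3$ has a compact leaf, by Novikov's theorem \cite{Novikov}.
\end{proof}

\subsection{Manifolds of Euler characteristic zero}

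We use the following theorem of Asimov \cite{Asimov}. If a compact connected manifold of dimension at least four has a nowhere zero vector field pointing outwards along the boundary, then it can be built from the empty set by attaching round handles.

\begin{proof}[Proof of Theorem \ref{thm:second}]
By Lemma \ref{lem:contraction}, it suffices to construct a free action of $\bb_r$ for each $r$. Since $\chi(M)=0$, the manifold $M$ has a nowhere zero vector field. Adding the radial field of $D^4$ gives a nowhere zero, outward pointing field on $M\times D^4$. By Asimov's theorem and Corollary \ref{cor:round}, $M\times D^4$ is stably admissible. So $M\times D^{m+1}$ is admissible for all large $m$, and we restrict the action to its boundary $M\times S^m$.
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

We describe the orbit foliations of the actions in Theorem \ref{thm:main}, apply Theorem \ref{thm:second} to semisimple groups, and say what is missing for larger groups acting on spheres.

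\subsection{Foliations by hyperbolic surfaces}

\begin{cor}
For every $k\geq2$, the sphere $S^{4k-1}$ has a smooth two-dimensional foliation and a smooth Riemannian metric in which every leaf has constant curvature $-1$. There is an exact $2$--form on the sphere which restricts to the area form on each leaf.
\end{cor}

\begin{proof}
Take the foliation spanned by $X$ and $Y$, and any metric in which these fields are orthonormal. The relation $[X,Y]=Y$ implies that the leaves have curvature $-1$. By \eqref{eq:exact}, the form $d\theta$ restricts to their area form.
\end{proof}

In particular these foliations have no non-zero transverse invariant measure, since the associated closed current would pair positively with $d\theta$.

\subsection{Semisimple groups}

\begin{cor}\label{cor:semisimple}
Let $H$ be a connected semisimple Lie group with finite centre and maximal compact subgroup $K$. If $M$ is closed and connected with $\chi(M)=0$, then $H$ acts smoothly and locally freely on $K\times M\times S^m$ for all sufficiently large $m$.
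\end{cor}

\begin{proof}
In an Iwasawa decomposition $H=KAN$, the subgroup $AN$ is simply connected and solvable. By Theorem \ref{thm:second} it acts locally freely on $P=M\times S^m$. The induced $H$--manifold $H\times_{AN}P$ is diffeomorphic to $K\times P$. Its stabilizers are conjugate to those of $AN$ on $P$, so they are discrete.
\end{proof}

For example, $SL_r(\C)$ acts locally freely on the simply connected manifold $SU(r)\times S^3\times S^m$ for large $m$.

\subsection{Larger groups on spheres}

The proof of Theorem \ref{thm:second} cannot produce an action on a single sphere, since it needs the manifold $M\times D^{m+1}$ to have Euler characteristic zero. A further ingredient is certainly required: by Adams' theorem \cite{Adams}, a Lie algebra $\g$ can act freely on $S^n$ only if $n+1$ is divisible by a power of two which grows exponentially with $\dim\g$.

For a Lie algebra with a contraction, Proposition \ref{prop:join} reduces the existence question to finding a free action on a single homology sphere which bounds a contractible manifold. The fundamental group of that homology sphere is unrestricted, and for $\aff$ this freedom allowed us to use a homogeneous space. We do not know of such a homology sphere for the Heisenberg algebra.

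\end{document}
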